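\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\sumstar}{\sideset{}{^\star}\sum}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[A power saving in the sixth moment]{A power saving in the sixth moment of Dirichlet $L$-functions to almost all prime moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the shifted sixth moment of the Dirichlet $L$-functions to a single prime modulus $q$, with a short average on the critical line. We prove the complete asymptotic formula conjectured by Conrey, Farmer, Keating, Rubinstein and Snaith, with all lower order terms and a power saving in the error term, for all but $O(Q^{1-\delta})$ primes $q\in(Q,2Q]$.
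\end{abstract}

\maketitle

\section{Introduction}

Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} conjectured asymptotic formulas, with power saving error terms, for all even moments of the Dirichlet $L$-functions modulo $q$. For the fourth moment and prime $q$ the leading term was found by Heath-Brown \cite{HB}, and the full formula thirty years later by Young \cite{Y4}. For the sixth moment Huxley \cite{H} obtained the right upper bound on average over all $q\le Q$. Conrey, Iwaniec and Soundararajan \cite{CIS} proved the conjecture with this average and a further short average on the critical line. The second average was removed by Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR}. Both proofs pass from $q$ to a complementary divisor, and for this $q$ has to run smoothly over all integers. They do not apply to individual moduli, or to the average over primes. In this paper we obtain the full formula for all prime moduli outside a set which is thin by a power.

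Let $q\in(Q,2Q]$ be a prime and $\kappa\in\{0,1\}$. We write $\mathbb E$ for $2/(q-1)$ times the sum over the primitive $\chi\bmod q$ with $\chi(-1)=(-1)^\kappa$. For triples $A$, $B$ of complex numbers put
$$
\cL(A,B)=\mathbb E\prod_{\alpha\in A}L(\tfrac12+\alpha,\chi)\prod_{\beta\in B}L(\tfrac12+\beta,\bar\chi).
$$
Define $\tau_A$ by $\sum\tau_A(n)n^{-s}=\prod_{\alpha\in A}\zeta(s+\alpha)$. The series $\sum\tau_A(n)\tau_B(n)/n$ is continued by
$$
Z(A,B)=\prod_{\alpha,\beta}\zeta(1+\alpha+\beta)\prod_p\Bigl(\prod_{\alpha,\beta}(1-p^{-1-\alpha-\beta})\sum_{n\ge0}\frac{\tau_A(p^n)\tau_B(p^n)}{p^n}\Bigr),
$$
where the product over $p$ converges absolutely if $\re(\alpha+\beta)>-1/2$ for all pairs. Let
$$
X(s)=\Bigl(\frac q\pi\Bigr)^{1/2-s}\frac{\Gamma((1-s+\kappa)/2)}{\Gamma((s+\kappa)/2)}.
$$
The conjectured value of $\cL$ is $\cZ=\cZ_0+\cZ_1+\cZ_2+\cZ_3$, where
\begin{multline*}
\cZ_j(A,B)=\sum_{\substack{A_0\subset A,\ B_0\subset B\\|A_0|=|B_0|=j}}\ \prod_{z\in A_0\cup B_0}X(\tfrac12+z)\\
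\times Z\bigl((A\setminus A_0)\cup(-B_0),\,(B\setminus B_0)\cup(-A_0)\bigr).
\end{multline*}
(Unions are taken with multiplicity.) Let $J$ be a sufficiently large absolute constant. Let $\mathcal W$ be the set of functions $\Phi$ which are holomorphic on $|\im t|\le1/8$ and satisfy $|\Phi(t)|\le(1+|t|)^{-J}$ there.

\begin{theorem}\label{thm}
Let $\delta=1/40000$ and let $Q$ be large. For all but $O(Q^{1-\delta})$ primes $q\in(Q,2Q]$ we have
$$
\int_{\mathbb R}\Phi(t)\,\cL(A+it,B-it)\,\mathrm dt=\int_{\mathbb R}\Phi(t)\,\cZ(A+it,B-it)\,\mathrm dt+O(Q^{-\delta}),
$$
simultaneously for both $\kappa$, all $\Phi\in\mathcal W$, and all $A$, $B$ with entries of absolute value at most $1/(2\log Q)$. The implied constants are absolute.
\end{theorem}

In particular, for these primes,
$$
\mathbb E\int_{\mathbb R}\Phi(t)\,|L(\tfrac12+it,\chi)|^6\,\mathrm dt=P_{\Phi,\kappa}(\log q)+O(q^{-\delta}).
$$
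Here $P_{\Phi,\kappa}$ is the polynomial of \cite{CFKRS}. Its top coefficient, in degree nine, is
$$
\frac{42}{9!}\prod_p\Bigl(1-\frac1p\Bigr)^4\Bigl(1+\frac4p+\frac1{p^2}\Bigr)\int_{\mathbb R}\Phi(t)\,\mathrm dt.
$$

\begin{remark}
The weight $|\Gamma(\frac14+\frac{it}2)|^6$ of \cite{CIS} is a constant multiple of a member of $\mathcal W$. The error term also saves a power for $\Phi(t)=\phi(t\log Q)$, if $\hat\phi$ is smooth and supported in a small enough fixed neighbourhood of $0$. So a window of bounded length in units of the mean spacing of the zeros suffices. We are not able to remove the average over $t$ altogether, as \cite{CLMR} does for the sum over all moduli.
\end{remark}

The body of the paper is devoted to the following estimate. Sums over $q$ always run over the primes in $(Q,2Q]$.

\begin{proposition}\label{prop}
Suppose that the six entries of $A$ and $B$ have absolute values $j/\log Q$, $1\le j\le6$, in some order. Then
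$$
\sum_q\ \sup_{\Phi\in\mathcal W}\Bigl|\int_{\mathbb R}\Phi(t)\,(\cL-\cZ)(A+it,B-it)\,\mathrm dt\Bigr|\ll Q^{1-2\delta}.
$$
\end{proposition}

The problem leads to the sum of $\tau_A(n)e(n\theta)$ over $n\asymp N$, with $N$ up to about $Q^{3/2}$. A bound $V$ for this sum on the minor arcs gives an error of size $V/Q$ for a typical $q$. The classical bound is $V=N^{2/3+\eps}$, which just fails to save anything. We shall prove that the values above $N^{13/20}$ carry a share of the mean square which is small by a power. For this we approximate $\theta$ by fractions whose denominators have a small prime factor, and we compare the dual sums at denominators which differ only in that factor.

Holding one factor of the modulus fixed through Cauchy's inequality and Poisson summation, in order to gain square-root cancellation modulo that factor, is a device of Luo \cite{Luo} and of Munshi and Sengupta \cite{MS}. Overlapping arcs with prescribed denominators go back to Jutila \cite{J}, and Munshi \cite{M} used them with factorable denominators. The mean square estimate of \cite{J} leaves too large a part of the circle uncovered for us, and we use Young's large sieve for rationals \cite{Y} instead. The large values argument is of Hal\'asz--Montgomery type. The treatment of the major arcs is standard (compare \cite{BBMZ}). The identity of Euler products in Section~\ref{sec-main} is due to Conrey and Keating \cite{CK} (see also \cite{Ng}).

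Let us see how Proposition~\ref{prop} implies Theorem~\ref{thm}. Let $z_1,\dots,z_6$ be the entries of $A\cup(-B)$. Since $X(s)X(1-s)=1$, we have
$$
\cZ(A+it,B-it)=\prod_{\alpha\in A}X(\tfrac12+it+\alpha)\sum_{I}\frac{Z(I,-I^c)}{\prod_{z\in I}X(\frac12+it+z)},
$$
where $I$ runs over the twenty triples among the $z_j$. The last sum is symmetric in the $z_j$, and near the origin it has at most simple poles along the hyperplanes $z_i=z_j$. Its product with $\prod_{i<j}(z_i-z_j)$ is holomorphic and alternating, so the sum itself is holomorphic. Now apply Cauchy's formula on the torus $|z_j|=j/\log Q$. It shows that the proposition still holds when the supremum is also taken over all shifts of size at most $1/(2\log Q)$. This supremum can therefore exceed $Q^{-\delta}$ for only $O(Q^{1-\delta})$ primes.

\section{The set up}

From now on $A$ and $B$ are as in Proposition~\ref{prop}, and $\sigma_0=10/\log Q$. The letter $\eps$ denotes a sufficiently small positive constant, which may change from line to line. A \emph{test function} is a smooth function supported in $[1,4]$ whose derivatives of order at most $J_0$ are $O(1)$. Here $J_0$ is large in terms of $\eps$, and $J$ is large in terms of $J_0$. Mellin and Fourier transforms are written $\tilde f$ and $\hat f$, and $c_r(h)$ is the Ramanujan sum.

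As in \cite{CIS} we use an even function which vanishes at the unwanted poles. Put
\begin{align*}
G(s)&=e^{s^2}\prod_{\alpha,\beta}\Bigl(1-\frac{4s^2}{(\alpha+\beta)^2}\Bigr),\\
\gamma(s,t)&=\Bigl(\frac q\pi\Bigr)^{3s}\prod_{z}\frac{\Gamma((\frac12+z+s+\kappa)/2)}{\Gamma((\frac12+z+\kappa)/2)},\qquad X_t=\prod_zX(\tfrac12+z),
\end{align*}
where $z$ runs over $(A+it)\cup(B-it)$. The root numbers of $\chi$ and $\bar\chi$ cancel, so the functional equation gives
\begin{equation}\label{afe}
\cL(A+it,B-it)=I_t(A,B)+X_t\,I_t(-B,-A),
\end{equation}
with
$$
I_t(A,B)=\frac1{2\pi i}\int_{(\sigma_0)}\cL(A+s+it,B+s-it)\gamma(s,t)G(s)\frac{\mathrm ds}s.
$$
(In $I_t(-B,-A)$ the factor $\gamma$ is formed with $-B$, $-A$.)

Suppose that we replace $\cL$ by $\cZ_0+\cZ_1$ in this integral and move the line to $\re s=-1/10$. The poles at $2s=-\alpha-\beta$ are cancelled by $G$. On the new line $\gamma$ contributes $q^{-3/10}$, and the factors $X$ contribute at most $q^{1/5}$. We obtain
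$$
(\cZ_0+\cZ_1)(A+it,B-it)+O\bigl(Q^{-1/10+\eps}(1+|t|)^{O(1)}\bigr).
$$
Moreover $X_t\,\cZ_j(-B+it,-A-it)=\cZ_{3-j}(A+it,B-it)$. So the two terms of \eqref{afe} together produce $\cZ$, and we have to bound the cost of the replacement. As $X_t$ is holomorphic and $O(1+|t|)$ for $|\im t|\le1/8$, the second term has the same shape as the first, with $J-1$ for $J$. We treat only the first.

For a function $F$ on $(0,\infty)^2$ set
$$
E_q(F)=\frac1{(2\pi i)^2}\int_{(\sigma_0)}\int_{(\sigma_0)}(\cL-\cZ_0-\cZ_1)(A+z_1,B+z_2)\,\tilde F(z_1,z_2)\,\mathrm dz_1\mathrm dz_2.
$$
The cost of the replacement is $E_q(F)$ with
$$
F(x,y)=\int_{\mathbb R}\Phi(t)\Bigl(\frac yx\Bigr)^{it}\frac1{2\pi i}\int_{(\sigma_0)}(xy)^{-s}\gamma(s,t)G(s)\frac{\mathrm ds}s\,\mathrm dt.
$$
Move $s$ to a line $\re s=\sigma\in[\sigma_0/2,1]$, and $t$ to $\im t=\pm1/8$. For $i+j\le J/2$ this gives
$$
x^iy^j\partial_x^i\partial_y^jF(x,y)\ll Q^\eps(xy/Q^3)^{-\sigma}\min(x/y,y/x)^{1/8}.
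$$
We apply a smooth dyadic partition of unity and separate the variables in each piece by a Fourier series. Only the Fourier coefficients depend on $q$ and $\Phi$, and our bounds for them do not. Hence
\begin{multline}\label{dyadic}
\sum_q\sup_\Phi|E_q(F)|\ll Q^\eps\sum_{M,N\in2^{\mathbb Z}}\min\Bigl(\Bigl(\frac{Q^3}{MN}\Bigr)^{\sigma_0},\frac{Q^3}{MN}\Bigr)\\
\times\min\Bigl(\frac MN,\frac NM\Bigr)^{1/8}\mathfrak E(M,N).
\end{multline}
Here $\mathfrak E(M,N)$ is the supremum of $\sum_q|E_q(f_1\otimes f_2)|$ over $f_1(x)=W_1(x/M)$ and $f_2(y)=W_2(y/N)$, with test functions $W_1$, $W_2$ independent of $q$.

The approximate functional equation for $L^3$ and the hybrid large sieve (see \cite[Chapters 5 and 7]{IK}) give the standard bound
\begin{equation}\label{sixth}
\sum_{c\le C}\ \sumstar_{\chi\bmod c}\int_{-T}^T|L(\sigma+it,\chi)|^6\,\mathrm dt\ll(CT)^\eps\bigl(C^2T+(CT)^{3/2}\bigr)
\end{equation}
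for $C,T\ge1$ and $\sigma=1/2+O(1/\log Q)$. On the lines $\re z_i=\sigma_0$ the functions $\cZ_0$ and $\cZ_1$ are $O(Q^\eps(1+|z_1|+|z_2|))$. So for all $M$ and $N$ we have
\begin{equation}\label{crude}
\mathfrak E(M,N)\ll Q^{1+\eps}(MN)^{\sigma_0}.
\end{equation}

Next we open the Dirichlet series for $\cL$ and $\cZ_0$. For $q\nmid mn$ we have
$$
\mathbb E\,\chi(m)\bar\chi(n)=\sum_\pm(\pm1)^\kappa\Bigl(1_{q\mid m\mp n}-\frac1{q-1}\Bigr).
$$
The terms $m=n$ match $\cZ_0$. Put $\Delta_q(h)=1_{q\mid h}-1/q$ and
\begin{align*}
\mathcal C^\pm(h)&=\sum_{m\mp n=h}\frac{\tau_A(m)\tau_B(n)}{\sqrt{mn}}f_1(m)f_2(n),\\
\mathfrak O_q&=\frac1{(2\pi i)^2}\int_{(1/8)}\int_{(1/8)}\cZ_1(A+z_1,B+z_2)\tilde f_1(z_1)\tilde f_2(z_2)\,\mathrm dz_1\mathrm dz_2.
\end{align*}
(No pole is met on moving the lines from $\sigma_0$ to $1/8$.) Suppose that $M,N\ge1/4$ and $MN\le Q^4$. Estimating the terms with $q\mid mn$ trivially we find
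\begin{equation}\label{open}
E_q(f_1\otimes f_2)=\sum_\pm(\pm1)^\kappa\sum_{h\ne0}\Delta_q(h)\mathcal C^\pm(h)-\mathfrak O_q+O\Bigl(Q^\eps\Bigl(\frac1Q+\frac{\sqrt{MN}}{Q^2}\Bigr)\Bigr).
\end{equation}
If $M$ or $N$ is below $1/4$, then simply $E_q=-\mathfrak O_q$. In all cases $\mathfrak O_q\ll Q^\eps(MN/Q^2)^{1/8}$. Also
\begin{equation}\label{delta}
\sum_q|\Delta_q(h)|\ll1\qquad\text{for }0<|h|\le Q^{5}.
\end{equation}
These bounds dispose of the short sums.

\begin{lemma}\label{lem-short}
If $MN\le Q^{1.9}$, then $\mathfrak E(M,N)\ll Q^{1+\eps}(MN/Q^2)^{1/8}$.
\end{lemma}

\section{The major arcs}

In this section and the next three we assume $Q^{0.9}\le N\le Q^2$. We fix a test function $W$ and study
$$
\cS(\theta)=\sum_n\tau_A(n)W(n/N)e(n\theta).
$$
By Parseval's identity $\int_0^1|\cS|^2\ll N^{1+\eps}$. We shall use the parameters
$$
Y=N^{1/2},\qquad P=N^{1/400},\qquad K=N^{1/1000},\qquad D=N^{1/12000}.
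$$
The major arcs consist of the points $b/r+\xi$ with $(b,r)=1$, $r\le Y/D$ and $|\xi|\le1/(rDY)$. Their complement in $\mathbb R/\mathbb Z$ is denoted by $\mathfrak m$.

The series $\mathcal D(s,b/r)=\sum\tau_A(n)e(nb/r)n^{-s}$ is a finite combination of products of Hurwitz zeta functions. Its only possible poles are simple ones at $s=1-\alpha$, $\alpha\in A$. Let $A'=A\setminus\{\alpha\}$. Then the residue is
\begin{equation}\label{lambda}
\lambda_\alpha(r)=\prod_{\alpha'\in A'}\zeta(1+\alpha'-\alpha)\prod_{p^j\| r}\Bigl(\prod_{\alpha'\in A'}(1-p^{-1-\alpha'+\alpha})\sum_{k\ge j}\frac{\tau_{A'-\alpha}(p^k)}{p^k}\Bigr).
\end{equation}
To see this, suppose first that the entries of $A'$ have large real parts, and write $\mathcal D=\sum_k\tau_{A'}(k)k^{-s}\sum_le(klb/r)l^{-s-\alpha}$. The inner series has a pole only when $r\mid k$. So the residue is $\sum_{r\mid k}\tau_{A'-\alpha}(k)/k$, and \eqref{lambda} follows by analytic continuation. Our shifts are separated by $1/\log Q$, whence $\lambda_\alpha(r)\ll Q^\eps r^{-1+\eps}$. Put
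$$
\cS_r(\xi)=\sum_{\alpha\in A}\lambda_\alpha(r)\int_0^\infty W(x/N)x^{-\alpha}e(\xi x)\,\mathrm dx.
$$
For $r\le N$ we have
\begin{equation}\label{decay}
\cS_r(\xi)\ll N^{1+\eps}r^{-1}(1+N|\xi|)^{-J_0}.
\end{equation}

Consider a major arc with $R_0\le r<2R_0$, and let $T=N^\eps Y/(R_0D)$. We apply Mellin inversion to $W(x/N)e(\xi x)$ and move to the critical line. The part $|t|>T$ is negligible by partial integration. So, up to a negligible error,
$$
\cS(b/r+\xi)-\cS_r(\xi)=\int_0^\infty\frac{W(x/N)}{\sqrt x}\Bigl(\frac1{2\pi}\int_{-T}^T\mathcal D(\tfrac12+it,b/r)x^{it}\,\mathrm dt\Bigr)e(\xi x)\,\mathrm dx.
$$
We use Plancherel's formula in $\xi$ and then in $\log x$. It shows that the square of the right side has integral $O(\int_{-T}^T|\mathcal D(\frac12+it,b/r)|^2\mathrm dt)$ over $\xi\in\mathbb R$.

Sorting $n$ by $d=(n,r)$ and introducing Gauss sums, we have
$$
\mathcal D(s,b/r)=\sum_{cd=r}\frac1{d^s\varphi(c)}\sum_{\chi\bmod c}g(\bar\chi)\chi(b)\sum_m\frac{\tau_A(dm)\chi(m)}{m^s}.
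$$
The last series is $\prod_\alpha L(s+\alpha,\chi^*)$ times a finite Euler product, where $\chi^*$ is the primitive character inducing $\chi$. That Euler product is $O(N^\eps)$ on $\re s=1/2$. On this line orthogonality in $b$ gives
$$
\sumstar_{b\bmod r}|\mathcal D(s,b/r)|^2\ll N^\eps\sum_{c\mid r}\ \sumstar_{\chi\bmod c}\ \prod_{\alpha\in A}|L(s+\alpha,\chi)|^2.
$$
Each $c$ divides $O(R_0/c)$ of the moduli $r$. By H\"older's inequality and \eqref{sixth}, the sum over $r$ of the integral over $|t|\le T$ is
$$
\ll N^\eps\bigl(R_0^2T+(R_0T)^{3/2}\bigr)\ll N^\eps(R_0T)^2.
$$
Summing over dyadic $R_0$ we arrive at the next lemma.

\begin{lemma}\label{lem-major}
We have
$$
\sum_{r\le Y/D}\ \sumstar_{b\bmod r}\int_{|\xi|\le1/(rDY)}|\cS(b/r+\xi)-\cS_r(\xi)|^2\,\mathrm d\xi\ll N^{1-1/6000+\eps}.
$$
\end{lemma}

\section{Factorable denominators}

Let $H=\lceil4DY\rceil$. A point $\theta\in\mathfrak m$ lies between two consecutive Farey fractions $a/u$ and $b/v$ of order $H$. As $u+v>H$, one denominator, say $v$, exceeds $H/2$. Then $|u\theta-a|\le1/v<1/(DY)$, which forces $u>Y/D$. So the Farey interval has length $1/(uv)\le1/N$. Recall that a Farey interval is determined by its ordered pair of denominators, and that these are coprime.

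Let $\mathcal N$ be the set of coprime pairs $(j,k)$ with $K<j,k\le2K$. The fractions
$$
\frac{ja+kb}{ju+kv},\qquad(j,k)\in\mathcal N,
$$
are distinct and reduced, and they lie in the Farey interval. Their denominators are in $(C,4C]$, where
$$
C=KH\asymp KDY.
$$
We want many of these denominators to have a prime factor in $(P,2P]$. Until the end of Section~\ref{sec-minor}, $p$ and $p'$ denote primes in this range.

Since $4K^2<P$, the ratios $-k/j$ are distinct modulo $p$. They form a set $\Omega_p\subset\mathbb F_p^\times$ of density $\rho_p=|\mathcal N|/(p-1)$. Put
$$
\mu=\sum_p\rho_p\asymp K^2/\log N.
$$
For coprime $u,v\le H$ let $\nu(u,v)$ be the number of triples $(j,k,p)$ with $p\mid ju+kv$. This is also the number of $p\nmid uv$ with $u\bar v\in\Omega_p$. Call $(u,v)$ \emph{bad} if $\nu(u,v)\le\mu/4$.

To count bad pairs we use Young's inequality \cite[Corollary 1.4]{Y}. In its dual form it states that
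\begin{equation}\label{young}
\sum_{\substack{u,v\le H\\(u,v)=1}}\Bigl|\sum_{d\le D_0}\ \sumstar_{\chi\bmod d}c_\chi\,\chi(u)\bar\chi(v)\Bigr|^2\ll(D_0^2+H^2)^{1+\eps}\sum_\chi|c_\chi|^2
\end{equation}
for any $D_0\ge1$ and any complex numbers $c_\chi$. Define $\psi_p(u,v)=\rho_p-1_{\Omega_p}(u\bar v)$ if $p\nmid uv$, and $\psi_p(u,v)=0$ otherwise. This is a combination of the $\chi(u)\bar\chi(v)$ with $\chi$ primitive modulo $p$, and the squares of the absolute values of its coefficients have sum at most $\rho_p$. Let
$$
\Psi=\sum_{p_1<\dots<p_{200}}\psi_{p_1}\cdots\psi_{p_{200}}.
$$
Since $(2P)^{200}\ll Y$, the inequality \eqref{young} gives $\sum_{u,v}|\Psi(u,v)|^2\ll H^{2+\eps}\mu^{200}$.

Only $O(1)$ of our primes divide $uv$. So at a bad pair we have $\sum_p\psi_p\ge\mu/2$, while $\sum_p|\psi_p|^i\le2\mu$ for every $i\ge1$. By Newton's identities
$$
\Psi=\frac1{200!}\Bigl(\sum_p\psi_p\Bigr)^{200}+O(\mu^{199})\gg\mu^{200}.
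$$
Hence the number of bad pairs is $O(H^{2+\eps}\mu^{-200})=O(D^2N^{3/5+\eps})$. Each accounts for a part of $\mathfrak m$ of measure at most $1/N$. We have proved the following.

\begin{lemma}\label{lem-cover}
There is a set $\mathfrak X\subset\mathfrak m$ of measure $O(D^2N^{-2/5+\eps})$ with the following property. For every $\theta\in\mathfrak m\setminus\mathfrak X$ there are $\gg K^2/\log N$ triples $(p,\ell,a\bmod p\ell)$ such that
$$
C<p\ell\le4C,\qquad(a,p\ell)=1,\qquad\Bigl\|\theta-\frac a{p\ell}\Bigr\|\le\frac1N.
$$
\end{lemma}

\section{A character sum}

Let $\omega(x)=(1+x^2)^{-1}$, so that $\hat\omega(y)=\pi e^{-2\pi|y|}$. Suppose that $p\ne p'$, $(pp',c)=1$, $(a,pc)=(a',p'c)=1$ and $U>0$. We need a bound for the correlation of Kloosterman sums
$$
\mathfrak K=\sum_{m\in\mathbb Z}\omega(m/U)\,S(a,m;pc)\,S(a',m;p'c).
$$
We open the Kloosterman sums, which are real, and apply Poisson summation. This gives
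$$
\mathfrak K=U\sum_{h\in\mathbb Z}\hat\omega\Bigl(\frac{hU}{pp'c}\Bigr)\mathfrak C(h),\qquad
\mathfrak C(h)=\sumstar_{\substack{x\bmod pc,\ x'\bmod p'c\\p'x-px'\equiv h\bmod pp'c}}e\Bigl(\frac{a\bar x}{pc}-\frac{a'\overline{x'}}{p'c}\Bigr).
$$
For $h=0$ the congruence forces $p\mid x$, so $\mathfrak C(0)=0$.

Let $h\ne0$. The congruence determines $x\bmod p$ and $x'\bmod p'$. Modulo $c$ we take $y=\overline{p'x}$ as the variable, so that $\overline{px'}\equiv y\,\overline{(1-hy)}$. By the Chinese remainder theorem there are integers $u$, $u'$ coprime to $c$ with
$$
|\mathfrak C(h)|\le\Bigl|\sum_{\substack{y\bmod c\\(y(1-hy),c)=1}}e\Bigl(\frac{uy+u'y\,\overline{(1-hy)}}c\Bigr)\Bigr|.
$$
Put $z=1-hy$. It is a unit modulo $hc$ with $z\equiv1\bmod h$, and $\bar z-1\equiv hy\bar z\bmod hc$. So the phase equals
$$
\frac{u(1-z)+u'(\bar z-1)}{hc}.
$$
We remove the condition $(y,c)=1$ by M\"obius inversion. For $f\mid c$ the condition $f\mid y$ means $z\equiv1\bmod hf$, and we detect it with additive characters modulo $hf$. For each $f$ we obtain an average, with coefficients of modulus one, of Kloosterman sums $S(n,\pm u';|h|c)$. As $(u',hc)\le|h|$, Weil's bound \cite[Corollary 11.12]{IK} gives $\mathfrak C(h)\ll|h|^{1+\eps}c^{1/2+\eps}$. It remains to sum over $h$.

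\begin{lemma}\label{lem-char}
We have $\mathfrak K\ll Uc^{1/2+\eps}(P^2c/U)^{2+\eps}$.
\end{lemma}

\section{The minor arcs}\label{sec-minor}

By Dirichlet's theorem every $\theta\in\mathfrak m$ is within $1/r^2$ of a reduced fraction with denominator $r\in(Y/D,DY]$. In $\cS$ we write $n=n_1n_2n_3$ and sum over the largest variable by partial summation. This gives the classical bound (see \cite[Chapter 13]{IK})
$$
\cS(\theta)\ll N^\eps\sum_{m\ll N^{2/3}}\min\Bigl(\frac Nm,\frac1{\|m\theta\|}\Bigr)\ll N^\eps\Bigl(\frac Nr+N^{2/3}+r\Bigr)\ll N^{2/3+\eps}.
$$
It is good enough on the exceptional set of Lemma~\ref{lem-cover}, where it yields
\begin{equation}\label{exc}
\int_{\mathfrak X}|\cS(\theta)|^2\,\mathrm d\theta\ll D^2N^{14/15+\eps}.
\end{equation}

Now fix $\xi$ with $|\xi|\le1/N$. Let $\eta$ be smooth, with $\eta(x)=0$ for $x\le1/2$ and $\eta(x)=1$ for $x\ge1$. Put
$$
w(\mathbf x)=W(x_1x_2x_3/N)\,e(\xi x_1x_2x_3)\prod_{i=1}^3\eta(x_i)x_i^{-\alpha_i}.
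$$
A smooth dyadic piece of $w$ with $x_i\asymp N_i$ has Fourier transform $O(N\prod(1+N_i|y_i|)^{-3})$, and $N_1N_2N_3\asymp N$. Therefore
\begin{equation}\label{what}
\hat w(\mathbf y)\ll N^{1+\eps}(1+N|y_1y_2y_3|)^{-3}.
\end{equation}
The same bound holds for $\mathbf y\cdot\nabla\hat w(\mathbf y)$. For $C<d\le4C$ and $(a,d)=1$, Poisson summation gives
$$
\cS(a/d+\xi)=\frac1{d^3}\sum_{\mathbf k\in\mathbb Z^3}\mathfrak A(\mathbf k)\,\hat w(\mathbf k/d),\qquad
\mathfrak A(\mathbf k)=\sum_{\mathbf x\bmod d}e\Bigl(\frac{ax_1x_2x_3+\mathbf k\cdot\mathbf x}d\Bigr).
$$
If $k_i=0$ for some $i$, the substitution $x_i\mapsto\bar ax_i$ shows that $\mathfrak A(\mathbf k)$ is independent of $a$. In general we replace $x_3$ by $\bar ax_3$, sort by $d_1=(x_3,d)$, and sum over $x_1$ and $x_2$. The result is
$$
\mathfrak A(\mathbf k)=d\sum_{d_1\mid(k_1,k_2,d)}d_1\,S\bigl(\bar ak_3,-k_1k_2/d_1^2;d/d_1\bigr).
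$$
To this we apply Selberg's identity (see \cite{K})
$$
S(m,n;c)=\sum_{d_2\mid(m,n,c)}d_2\,S(1,mn/d_2^2;c/d_2),
$$
and we put $g=d_1d_2$. We get
\begin{equation}\label{dual}
\cS(a/d+\xi)=\mathfrak c_d+\sum_{g\mid d}\cT_g(a,d;d),
\end{equation}
where $\mathfrak c_d$ is independent of $a$ and
\begin{align*}
\cT_g(a,d;y)&=\frac g{d^2}\sum_{m\ne0}b_g(m;y)\,S(\bar a,m;d/g),\\
b_g(m;y)&=\sum_{d_1d_2=g}\ \sum_{\substack{k_1k_2k_3=-mg^2\\d_1\mid(k_1,k_2),\ d_2\mid(k_3,k_1k_2/d_1^2)}}\hat w(\mathbf k/y).
\end{align*}
For fixed $g$ and $y$ the coefficients $b_g$ do not depend on $d$. Let $U_g=C^3/(Ng^2)$. By \eqref{what}, for $C\le y\le4C$ we have
\begin{equation}\label{bnorm}
\sum_{m\ne0}\frac{|b_g(m;y)|^2+|y\,\partial_yb_g(m;y)|^2}{\omega(m/U_g)}\ll N^{2+\eps}U_g.
\end{equation}
We also have the elementary inequality
$$
|\cT_g(a,d;d)|^2\ll\int_C^{4C}\bigl(|\cT_g(a,d;y)|^2+|y\,\partial_y\cT_g(a,d;y)|^2\bigr)\frac{\mathrm dy}y.
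$$
Take any set of pairs $(a,d)$ with $g\mid d$. Let $\mathbf G$ be the Gram matrix of the functions $m\mapsto S(\bar a,m;d/g)$ on $\mathbb Z$, for the weight $\omega(m/U_g)$. By duality and \eqref{bnorm}, the sum over this set satisfies
\begin{equation}\label{gram}
\sum_{(a,d)}|\cT_g(a,d;d)|^2\ll\frac{g^2N^{2+\eps}U_g}{C^4}\|\mathbf G\|=\frac{N^{1+\eps}}C\|\mathbf G\|.
\end{equation}

Suppose first that $d$ is fixed, and put $c=d/g$. Each class modulo $c$ contains at most $g$ values of $a$. Two applications of Parseval's identity modulo $c$ give
$$
\sum_{m\bmod c}\Bigl|\sum_ax_aS(\bar a,m;c)\Bigr|^2\le gc^2\sum_a|x_a|^2
$$
for any $x_a$. As $C^2\ge N$, it follows that
\begin{equation}\label{block}
\|\mathbf G\|\ll gc^2(1+U_g/c)\ll\frac{C^4}{Ng},\qquad\text{and so}\qquad\sumstar_{a\bmod d}|\cT_g(a,d;d)|^2\ll\frac{C^3N^\eps}g.
\end{equation}
The mean of $\cS(a/d+\xi)$ over $a$ is $O(N^{1+\eps}/C)$, because $|c_d(n)|\le(d,n)$. Averaging \eqref{dual} over $a$ and using \eqref{block} we deduce that $\mathfrak c_d\ll CN^\eps$.

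Now fix $\ell$. Let $\mathcal A$ be any set of pairs $(p,a\bmod p\ell)$ with $C<p\ell\le4C$ and $(a,p\ell)=1$. We claim that
\begin{equation}\label{halasz}
\sum_{(p,a)\in\mathcal A}\Bigl|\cS\Bigl(\frac a{p\ell}+\xi\Bigr)\Bigr|^2\ll N^\eps\bigl(C^3+|\mathcal A|\,C^{5/2}P^4\bigr).
\end{equation}
We apply Cauchy's inequality to \eqref{dual}, which has $O(N^\eps)$ terms. The terms $\mathfrak c_d$ are acceptable. The terms with $g>P$ are acceptable by \eqref{block}, since there are at most $P$ primes. So are the $O(1)$ primes $p$ which divide $\ell$.

In the remaining terms $g\le P$, hence $g\mid\ell$, and $p\nmid\ell$. We fix $g$ and use \eqref{gram}. The diagonal blocks of $\mathbf G$, one for each $p$, have norm $O(C^4/N)$ by \eqref{block}. To the other entries we apply Lemma~\ref{lem-char} with $c=\ell/g$ and $U=U_g\ge C/g^2$. Here $P^2c/U\ll Pg\le P^2$, so these entries are $O(N^\eps U_gC^{1/2}P^4)$. Thus
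$$
\|\mathbf G\|\ll\frac{C^4}N+N^\eps|\mathcal A|\frac{C^{7/2}P^4}N,
$$
and \eqref{halasz} follows.

Let $\mathfrak B$ be the set of $\theta\in\mathfrak m\setminus\mathfrak X$ with $|\cS(\theta)|>N^{13/20}$. Take for $\mathcal A$ the pairs with $a/(p\ell)+\xi\in\mathfrak B$. The left side of \eqref{halasz} is then at least $|\mathcal A|N^{1.3}$, whereas $C^{5/2}P^4\ll N^{1.27}$. So the second term on the right can be absorbed, and the left side is $O(C^3N^\eps)$. We sum this over $\ell\le4C/P$ and integrate over $|\xi|\le1/N$. By Lemma~\ref{lem-cover} each point of $\mathfrak B$ is counted $\gg K^2/\log N$ times. Consequently
$$
\int_{\mathfrak B}|\cS(\theta)|^2\,\mathrm d\theta\ll\frac{N^\eps C^4}{K^2PN}\ll N^{1+\eps}\frac{K^2D^4}P=N^{1-1/6000+\eps}.
$$
Together with \eqref{exc} this gives our estimate for large values.

\begin{lemma}\label{lem-minor}
We have
$$
\int_{\substack{\theta\in\mathfrak m\\|\cS(\theta)|>N^{13/20}}}|\cS(\theta)|^2\,\mathrm d\theta\ll N^{1-1/6000+\eps}.
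$$
\end{lemma}

\section{The error term}

We return to \eqref{open}. Put $M_0=\max(M,N)$ and $R=M_0^{2/5}$. In this section and the next we assume that
\begin{equation}\label{range}
Q^{0.95}\le M_0\le Q^{1.51},\qquad\min(M,N)\ge M_0^{0.99}.
\end{equation}
Let $\cS^{(1)}$ be the sum $\cS$ formed with $A$, $M$ and $W_1(x)/\sqrt x$. Let $\cS^{(2)}$ be formed with $B$, $N$ and $W_2(x)/\sqrt x$, and let $\lambda_\beta(r)$ be its residues. Fix the sign $\pm$. Then $\mathcal C^\pm(h)$ is the $h$-th Fourier coefficient of
$$
\cP(\theta)=(MN)^{-1/2}\cS^{(1)}(\theta)\cS^{(2)}(\mp\theta).
$$
We compare this function with
$$
\cP^\sharp(\theta)=(MN)^{-1/2}\sum_{r\le R}\ \sum_{\substack{b\in\mathbb Z\\(b,r)=1}}\cS^{(1)}_r(\theta-b/r)\,\cS^{(2)}_r(\mp(\theta-b/r)),
$$
whose Fourier coefficients are
\begin{equation}\label{model}
\mathcal C^\pm_\sharp(h)=\sum_{\alpha,\beta}\sum_{r\le R}\lambda_\alpha(r)\lambda_\beta(r)c_r(h)\,\cJ^\pm_{\alpha,\beta}(h),
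\end{equation}
with
$$
\cJ^\pm_{\alpha,\beta}(h)=\int\frac{f_1(h\pm y)f_2(y)}{(h\pm y)^{1/2+\alpha}\,y^{1/2+\beta}}\,\mathrm dy.
$$
Both $\mathcal C^\pm(h)$ and $\mathcal C^\pm_\sharp(h)$ vanish for $|h|>8M_0$.

Let $\mathfrak U$ be the union of the arcs $|\theta-b/r|\le M_0^{-0.98}$ with $r\le R$. These arcs are disjoint. By \eqref{range} each lies in the major arc about $b/r$, for either of the lengths $M$ and $N$. By \eqref{decay} each term of $\cP^\sharp$ is negligible outside its own arc. So Lemma~\ref{lem-major} and Cauchy's inequality give
$$
\int_{\mathfrak U}|\cP-\cP^\sharp|\ll\min(M,N)^{-1/12000+\eps}.
$$

Suppose next that $\theta\notin\mathfrak U$ and $|\cS^{(1)}(\theta)|>M^{13/20}$. If $\theta=b/r+\xi$ lies on a major arc for the length $M$, then $r>R$ or $|\xi|>M_0^{-0.98}$. In both cases $\cS^{(1)}_r(\xi)\ll M^{3/5+\eps}$ by \eqref{decay}, and therefore
$$
|\cS^{(1)}(\theta)|\le2|\cS^{(1)}(\theta)-\cS^{(1)}_r(\xi)|.
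$$
By Lemmas~\ref{lem-major} and \ref{lem-minor}, the integral of $|\cS^{(1)}|^2$ over all $\theta\notin\mathfrak U$ with $|\cS^{(1)}(\theta)|>M^{13/20}$ is $O(M^{1-1/6000+\eps})$. The same argument applies to $\cS^{(2)}$.

Let $\cP_1$ equal $\cP$ at those $\theta\notin\mathfrak U$ where $|\cS^{(1)}(\theta)|\le M^{13/20}$ and $|\cS^{(2)}(\mp\theta)|\le N^{13/20}$, and let it vanish elsewhere. We have shown that $\cP-\cP^\sharp=\cP_1+\cP_2$, with
$$
\|\cP_1\|_2\ll M_0^{3/20+\eps},\qquad\|\cP_2\|_1\ll\min(M,N)^{-1/12000+\eps}\ll Q^{-1/13000}.
$$
Fix a smooth compactly supported function $\phi$ which equals $1$ on $[-8,8]$. Then
$$
\mathcal C^\pm(h)-\mathcal C^\pm_\sharp(h)=\phi(h/M_0)\bigl(\hat\cP_1(h)+\hat\cP_2(h)\bigr).
$$
For the first part we use \eqref{delta}, Cauchy's inequality and Parseval's identity. They give
$$
\sum_q\Bigl|\sum_{h\ne0}\Delta_q(h)\phi(h/M_0)\hat\cP_1(h)\Bigr|\ll M_0^{1/2}\|\cP_1\|_2\ll M_0^{13/20+\eps}\ll Q^{0.99}.
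$$
For the second part Poisson summation gives
$$
\sum_{h\ne0}\Delta_q(h)\phi(h/M_0)e(-h\theta)=\frac{M_0}q\sum_{\substack{a\in\mathbb Z\\q\nmid a}}\hat\phi\Bigl(M_0\Bigl(\theta-\frac aq\Bigr)\Bigr)+O(1).
$$
The fractions $a/q$ are reduced, so they are spaced by at least $1/(4Q^2)$ as $a$ and $q$ vary. Hence the sum over $q$ of the absolute value of this expression is
$$
\ll\frac{M_0}Q\Bigl(1+\frac{Q^2}{M_0}\Bigr)+Q\ll Q,
$$
uniformly in $\theta$. Thus $\cP_2$ contributes $O(Q\|\cP_2\|_1)$, and we obtain the following lemma.

\begin{lemma}\label{lem-error}
Under \eqref{range} we have
$$
\sum_q\Bigl|\sum_{h\ne0}\Delta_q(h)\bigl(\mathcal C^\pm(h)-\mathcal C^\pm_\sharp(h)\bigr)\Bigr|\ll Q^{1-1/13000}.
$$
\end{lemma}

\section{The main term}\label{sec-main}

We now evaluate the contribution of \eqref{model} to \eqref{open}, for a single $q$. Fix $\alpha\in A$ and $\beta\in B$. For $h\ge0$ put
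$$
\cJ(h)=\sum_\pm(\pm1)^\kappa\bigl(\cJ^\pm_{\alpha,\beta}(h)+\cJ^\pm_{\alpha,\beta}(-h)\bigr).
$$
Placing the derivatives on the longer variable we see that $\cJ^{(j)}\ll M_0^{-j}$ for $j\le3$. So $\tilde\cJ(w)\ll M_0^{\re w}(1+|w|)^{-3}$ for $1/4\le\re w\le2$. Since $r\le R<q$ we have $c_r(qh)=c_r(h)$, and hence
$$
\sum_{h\ge1}\frac{\Delta_q(h)c_r(h)}{h^w}=(q^{-w}-q^{-1})\zeta(w)\sigma_r(w).
$$
Here $\sigma_r(w)$ is multiplicative in $r$, with $\sigma_{p^j}(w)=p^{j(1-w)}-p^{(j-1)(1-w)}$ for $j\ge1$. The right side has no pole at $w=1$.

We apply Mellin inversion and move to $\re w=1/4$. On this line we drop the term $q^{-1}$ and extend the sum over $r$ to infinity. The cost is
$$
\ll Q^\eps\Bigl(\frac{M_0^{1/4}}Q+\Bigl(\frac{M_0}{QR}\Bigr)^{1/4}\Bigr)\ll Q^{-1/50}.
$$
What remains is
\begin{equation}\label{mt}
\frac1{2\pi i}\int_{(1/4)}\tilde\cJ(w)q^{-w}\zeta(w)\mathcal G(w)\,\mathrm dw,\qquad\mathcal G(w)=\sum_{r\ge1}\lambda_\alpha(r)\lambda_\beta(r)\sigma_r(w).
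\end{equation}

We begin with the archimedean factor. We have
$$
\tilde\cJ(w)=\iint\bigl(|x-y|^{w-1}+(-1)^\kappa(x+y)^{w-1}\bigr)\frac{f_1(x)f_2(y)}{x^{1/2+\alpha}y^{1/2+\beta}}\,\mathrm dx\,\mathrm dy.
$$
Insert the Mellin integral for $f_1$ on $\re z_1=1/8$, and substitute $x=uy$. Set
$$
z_2=w-\alpha-\beta-z_1,\qquad s_1=\tfrac12-\alpha-z_1,\qquad s_2=\tfrac12-\beta-z_2.
$$
Then $s_1$, $s_2$, $w$ have positive real parts and sum $1$. The integral over $y$ is $\tilde f_2(z_2)$. The integral over $u$ is a sum of three beta integrals, and equals
\begin{multline*}
\frac{\Gamma(s_1)\Gamma(s_2)\Gamma(w)}\pi\bigl(\sin\pi s_1+\sin\pi s_2+(-1)^\kappa\sin\pi w\bigr)\\
=\frac4\pi\,\Gamma(w)\cos\frac{\pi w}2\ \prod_{i=1}^2\Gamma(s_i)\cos\frac{\pi(s_i-\kappa)}2.
\end{multline*}
Recall that
\begin{align*}
X(1-s)&=2q^{s-1/2}(2\pi)^{-s}\Gamma(s)\cos\frac{\pi(s-\kappa)}2,\\
\zeta(1-w)&=2(2\pi)^{-w}\Gamma(w)\cos\frac{\pi w}2\,\zeta(w).
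\end{align*}
It follows that
\begin{equation}\label{arch}
\tilde\cJ(w)q^{-w}\zeta(w)=\frac{\zeta(1-w)}{2\pi i}\int_{(1/8)}X(\tfrac12+\alpha+z_1)X(\tfrac12+\beta+z_2)\tilde f_1(z_1)\tilde f_2(z_2)\,\mathrm dz_1.
\end{equation}

We turn to the Euler product. Let $A'=A\setminus\{\alpha\}$, $B'=B\setminus\{\beta\}$ and
$$
A''=(A'+z_1)\cup\{-\beta-z_2\},\qquad B''=(B'+z_2)\cup\{-\alpha-z_1\}.
$$
For any prime $p$ write $x=1/p$, $y=p^{-w}$, $a_k=\tau_{A'-\alpha}(p^k)$ and $b_l=\tau_{B'-\beta}(p^l)$. Since $\sum_{j\le n}\sigma_{p^j}(w)=(y/x)^n$, we have
$$
\sum_{j\ge0}\sigma_{p^j}(w)\sum_{k,l\ge j}a_kb_lx^{k+l}=\sum_{k,l\ge0}a_kb_l\,x^{\max(k,l)}y^{\min(k,l)}.
$$
On the other hand
\begin{align*}
\sum_{n\ge0}\frac{\tau_{A''}(p^n)\tau_{B''}(p^n)}{p^n}&=\sum_{n\ge0}(xy)^n\sum_{k,l\le n}a_kb_l\,y^{k+l-2n}\\
&=(1-p^{w-1})^{-1}\sum_{k,l\ge0}a_kb_l\,x^{\max(k,l)}y^{\min(k,l)}.
\end{align*}
Now compare \eqref{lambda} with the definition of $Z(A'',B'')$, which contains nine zeta factors. Four of them are the factors $\zeta(1+\alpha'-\alpha)$ and $\zeta(1+\beta'-\beta)$ of $\lambda_\alpha\lambda_\beta$. One is $\zeta(1-w)$. The other four have absolutely convergent Euler products on $\re w=1/4$. Thus the two local formulas give
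$$
\zeta(1-w)\mathcal G(w)=Z(A'',B'').
$$
By this and \eqref{arch}, the integral \eqref{mt} is exactly the term of $\mathfrak O_q$ which belongs to the pair $(\alpha,\beta)$. We sum over the nine pairs.

\begin{lemma}\label{lem-main}
Under \eqref{range} we have, for every $q$,
$$
\sum_\pm(\pm1)^\kappa\sum_{h\ne0}\Delta_q(h)\,\mathcal C^\pm_\sharp(h)=\mathfrak O_q+O(Q^{-1/50}).
$$
\end{lemma}

\section{Conclusion}

Inserting Lemmas~\ref{lem-error} and \ref{lem-main} in \eqref{open}, we see that
\begin{equation}\label{final}
\mathfrak E(M,N)\ll Q^{1-1/13000}
\end{equation}
in the range \eqref{range}. We can now sum \eqref{dyadic}.

By Lemma~\ref{lem-short}, the pairs with $MN\le Q^{1.9}$ contribute $O(Q^{1-1/80+\eps})$. Among the others, consider those with
$$
MN>Q^{3.005}\qquad\text{or}\qquad\max(M/N,N/M)>Q^{0.005}.
$$
By \eqref{crude} and the decay of the weights in \eqref{dyadic}, they contribute $O(Q^{1-1/1600+\eps})$. There remain $O(\log^2Q)$ pairs. For these $Q^{0.95}\le M_0\le Q^{1.505}$ and $\min(M,N)\ge M_0Q^{-0.005}\ge M_0^{0.99}$, so \eqref{final} applies. Altogether
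$$
\sum_q\sup_\Phi|E_q(F)|\ll Q^{1-1/13000+\eps}\ll Q^{1-2\delta}.
$$
This bounds the cost of replacing $\cL$ by $\cZ_0+\cZ_1$ in each term of \eqref{afe}, and the proof of Proposition~\ref{prop} is complete.

\end{document}
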